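\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypotheses}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\diag}{\mathop{\mathrm{diag}}}

\begin{document}

\title{Arnold's variational principle in the large:\\ global maximizers,
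statistical equilibria,\\ and an H-theorem for planar vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Arnold's approach, a planar vortex is a critical point of a free energy,
which is the sum of the energy and of an entropy. We prove three global results
about such functionals, for nonnegative vorticity in the whole plane. First, an
explicit monotonicity condition on the profile makes a vortex the global
maximizer of its free energy. This proves a conjecture of Gallay and
\v{S}ver\'ak on the Gaussian and algebraic vortices. Next, the
Miller--Robert--Sommeria statistical equilibrium of a vortex patch of any shape,
with any finite number of levels, is unique. It is a circular vortex, and at
negative temperature the microcanonical and canonical ensembles are equivalent.
Finally, the free energy of the Gaussian vortex is a global Lyapunov functional
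for the Navier--Stokes equation in self-similar variables, at every Reynolds
number. Its production rate is comparable to an average of logarithmic Sobolev
deficits, which explains why viscosity cooperates with Arnold's method.
\end{abstract}

\section{Introduction}\label{sec1}

This paper is about the behavior of Arnold's energy--Casimir functionals
\cite{Arn} far from equilibrium. Gallay and \v{S}ver\'ak \cite{GS} analyzed the
second variation of these functionals at a planar vortex, and found that it
remains useful in the presence of viscosity. Their method has since been applied
to vortex rings \cite{GSring}, dipoles \cite{DG} and vortex crystals \cite{DD}.
It is local by nature, and \cite{GS} leaves three global questions aside. The
first is to decide which vortices maximize their free energy. The second is the
relation with Onsager's statistical theory, in which the basic problem is to know
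whether the conserved quantities determine the equilibrium. The third is to
understand why the viscous term has a good sign. We address them in this order.

\subsection{The free energy of a planar vortex}\label{ssec11}

For $M>0$, let $X_M$ be the set of all $\om\ge0$ on $\R^2$ such that
$\int\om\dd x=M$ and such that $\om\log(1+|x|)$ and $\om\log(1+\om)$ are
integrable. The stream function, the energy and the second moment are
\[
  \psi(x)=\frac1{2\pi}\int\log|x-x'|\,\om(x')\dd x'\,,\qquad
  E(\om)=-\frac12\int\psi\,\om\dd x\,,\qquad I(\om)=\int|x|^2\om\dd x\,.
\]
We say that $\om$ is {\em centered} if $\int x\,\om\dd x=0$, and we denote by
$\om^*$ its symmetric decreasing rearrangement. The following facts will be used
freely, see \cite[Propositions~2.2 and 3.1]{GS} and \cite[Lemma~2]{CL}.
\begin{itemize}
\item[(i)] If $\om\in X_M$, then $E(\om)$ is finite, and $\om\log\om$ and
$\om\log|x|$ are integrable.
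\item[(ii)] If $f$ is the difference of two elements of $X_M$, then
$E(f)=\frac12\|\nabla\Delta^{-1}f\|_{L^2}^2$. In particular, $E$ is convex on $X_M$.
\item[(iii)] We have $\om^*\in X_M$, $I(\om^*)\le I(\om)$ and $E(\om^*)\ge E(\om)$.
The last inequality is strict unless $\om$ is a translate of $\om^*$.
\end{itemize}
A radially decreasing vortex $\bar\om$, with stream function $\bar\psi$, is a
critical point on $X_M$ of the {\em free energy}
\begin{equation}\label{Fdef}
  F(\om)=E(\om)+\int\Phi(\om)\dd x\,,\qquad\hbox{where}\quad
  \Phi(0)=0\,,\quad\Phi'(\bar\om)=\bar\psi+\hbox{const}\,.
\end{equation}
The function $\Phi$ is concave on the range of $\bar\om$. Thus $F$ is the sum of
a convex and of a concave functional, and this is what makes global statements
difficult.

\subsection{Coordinates in which the energy is affine}\label{ssec12}

We use $y=\log(\pi|x|^2)$ as a radial coordinate, so that ${\rm d}x=e^y\dd y$ for
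radial integrands. If $\om\in X_M$ is radial and $0<m<M$, let $e^{Y(m)}$ be the
area of the smallest centered disc that carries the mass $m$. By (i) we have
$Y\in L^1(0,M)$, and Newton's theorem gives
\begin{equation}\label{YE}
  \psi=\frac1{4\pi}\int_0^M\Bigl(\max\bigl(y,Y(m)\bigr)-\log\pi\Bigr)\dd m\,,\qquad
  E(\om)=-\frac1{4\pi}\int_0^M m\bigl(Y(m)-\log\pi\bigr)\dd m\,.
\end{equation}
If $\om$ is nonincreasing, then $Y$ is locally Lipschitz and $1/\om=e^YY'$.

So the energy is an {\em affine} function of $Y$, and $\psi$ is jointly convex in
$(y,Y)$. It is therefore natural to join two vortices by taking geometric means
of the radii that enclose a given mass. This is a variant of McCann's
displacement interpolation \cite{Mc}. Transport arguments in the same spirit give
the radial logarithmic Hardy--Littlewood--Sobolev inequality \cite{CC}, and other
curves of radial densities are used in \cite{DYY} to study aggregation-diffusion
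equations.

\subsection{Overview of our results}\label{ssec13}

\subsubsection{Global maximizers}

It is conjectured in \cite[Section~3]{GS}, on numerical grounds, that the Gaussian
vortex $G(x)=e^{-|x|^2/4}$ and the algebraic vortices $(1+|x|^2)^{-\kappa}$ with
$\kappa\ge2$ maximize their free energy on $X_M$. This was known only for
$\kappa=2$, where it is the logarithmic Hardy--Littlewood--Sobolev inequality
\cite{CL}. Theorem~\ref{thm:max} shows that any vortex is a global maximizer if
the explicit function
\begin{equation}\label{Tr}
  r\,\longmapsto\,\frac1{\bar\om(r)}\int_r^\infty\bar\om(r')\,\bar\psi'(r')\dd r'
\end{equation}
is nonincreasing, and if $\Phi$ is suitably continued beyond the range of $\bar\om$.
The conjecture follows. For the Gaussian vortex we obtain the sharp inequality
\begin{equation}\label{newHLS}
  E(\om)\,\le\,\int_1^2\!\!\int_{\R^2}\frac{\om^q-\om}{q(q-1)}\dd x\dd q
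  \,+\,2\pi\bigl(1+\gamma_E-3\log2\bigr)\,,\qquad\om\in X_{4\pi}\,,
\end{equation}
where $\gamma_E$ is Euler's constant. We also show that a nondegenerate local
maximizer need not be a global one.

\subsubsection{Uniqueness of statistical equilibria}

The theory of Miller \cite{Mi} and of Robert and Sommeria \cite{Ro,RS} extends
Onsager's ideas \cite{On} so as to take all Casimir invariants into account. It
predicts that an ideal flow approaches a state of maximal mixing entropy. In
bounded domains this variational problem exhibits bifurcations \cite{CS}, and at
negative temperature the statistical ensembles need not be equivalent \cite{EHT}.
Uniqueness and equivalence are known in several situations for identical point
vortices, where the entropy is that of Boltzmann \cite{CLMP,Ki,CZD}. Radial
solutions of Liouville systems, which describe several species of point vortices,
are classified in \cite{LZ}. These models ignore the fact that the vorticity
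levels compete for the available area. We know of no general uniqueness theorem
at negative temperature when this constraint is kept.

Theorem~\ref{thm:MRS} gives one in the plane, with no restriction on the number
of levels, on their positive values, on their areas, or on the energy. The main
ingredient is a concavity property of Pr\'ekopa type \cite{Pr} for the partition
function of the mixture. It holds because the covariance matrix of the levels is
log-concave as a matrix-valued function, in the sense of Raufi \cite{Ra} and
Cordero-Erausquin \cite{CE}. We do not treat a continuum of levels or vorticities
of both signs, and we make no claim that the Euler flow converges to the
equilibrium.

\subsubsection{An H-theorem for viscous vortices}

The viscous stability proof in \cite{GS} rests on the positivity of a quadratic
form, which is established there by a spectral computation. The authors ask if
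this is a coincidence, and come back to the question in \cite{GSring}.
Theorem~\ref{thm:H} shows that it is the linearization of a global inequality:
the free energy of $G$ increases along all nonnegative solutions of the rescaled
Navier--Stokes equation. Indeed, the entropy of the Gaussian vortex is an average
of power entropies, as \eqref{newHLS} shows, and the production of free energy
can be estimated by applying the logarithmic Sobolev inequality to each power
$\om^q$. We deduce that
\begin{equation}\label{intro:stab}
  d(\om(t))^2+\int_0^td(\om(t'))^2\dd t'\,\le\,C\bigl(F(G)-F(\om_0)\bigr)\,,
  \qquad d(\om):=\inf_{z\in\R^2}\|\om-G(\cdot-z)\|_{L^1}\,,
\end{equation}
for data of arbitrary size, with a constant that does not depend on the Reynolds
number. In contrast with the relative entropy used by Gallay and Wayne \cite{GW},
the functional $F$ does not involve the second moment, whose balance law depends
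on rotational symmetry. The closest result we know is due to Carlen, Carrillo and
Loss \cite{CCL}, who proved that the logarithmic Hardy--Littlewood--Sobolev
functional is monotone along a fast diffusion flow.

\section{Global maximization of the free energy}\label{sec2}

We consider the same class of vortices as in \cite{GS}.

\begin{hyp}\label{hyp}
The function $\bar\om$ is radial, of class $C^2$, and tends to zero at infinity.
Its profile satisfies $\bar\om''(0)<0$ and
$0<-\bar\om'(r)\le C(1+r)^{-3-\ve}$ for all $r>0$, for some $C,\ve>0$.
\end{hyp}

Let $M=\int\bar\om\dd x$, and let $\Phi\in C^0([0,\infty))\cap C^1((0,\infty))$
satisfy \eqref{Fdef}. By analogy with a gas, we introduce the {\em pressure} and
the {\em temperature}
\[
  p(w)=\Phi(w)-w\Phi'(w)\,,\qquad T(w)=p(w)/w\,,\qquad w>0\,.
\]
Differentiating \eqref{Fdef} we find $\partial_rp(\bar\om)=-\bar\om\bar\psi'$. Hence
$T(\bar\om(r))$ is the positive function \eqref{Tr}.

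\begin{thm}\label{thm:max}
Under Hypotheses~\ref{hyp}, assume that $T$ is nondecreasing on $(0,\infty)$. Then
$F(\om)\le F(\bar\om)$ for all $\om\in X_M$. If $T$ is not constant on the range of
$\bar\om$, equality holds only for the translates of $\bar\om$.
\end{thm}

If the function \eqref{Tr} is nonincreasing, the assumption can always be met, for
instance by taking $T$ constant for $w\ge\bar\om(0)$.

\begin{proof}
The function $\Psi(t)=e^t\Phi(e^{-t})$ satisfies $\Psi'(t)=T(e^{-t})$, and is thus
concave. In particular $\Phi(w)\le Cw(1+|\log w|)$, so that $F$ is well defined on
$X_M$ with values in $[-\infty,\infty)$. Also $F(\bar\om)$ is finite, because
$|\bar\psi|\le C(1+|\log\bar\om|)$. We may assume that $F(\om)$ is finite and, by
(iii), that $\om=\om^*$. In the coordinates of Section~\ref{ssec12},
\[
  \int\Phi(\om)\dd x=\int_0^M\Psi\bigl(Y+\log Y'\bigr)\dd m\,.
\]
Let $\bar Y$, $\bar p$, $\bar T$ be the quantities associated with $\bar\om$, viewed
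as functions of $m$, and let $\eta=Y-\bar Y$. We have $\bar T=\bar p\,e^{\bar Y}\bar Y'$,
and the relation $\partial_rp(\bar\om)=-\bar\om\bar\psi'$ becomes
$\bar p'=-m\,e^{-\bar Y}/(4\pi)$. Since $\Psi$ and the logarithm are concave,
\begin{equation}\label{calib}
\begin{split}
  \Psi(Y+\log Y')-\Psi(\bar Y+\log\bar Y')
  &\le\bar T\Bigl(\eta+\log\Bigl(1+\frac{\eta'}{\bar Y'}\Bigr)\Bigr)\\
  &\le\bar T\Bigl(\eta+\frac{\eta'}{\bar Y'}\Bigr)
  =\bigl(\bar p\,e^{\bar Y}\eta\bigr)'+\frac{m\eta}{4\pi}\,.
\end{split}
\end{equation}
Integrating the equation for $\bar p$ from $m=M$, and using that $\bar Y$ increases,
we get $\bar p\,e^{\bar Y}\le C(M-m)$. We also have $\bar p\,e^{\bar Y}\le Cm$ near
$m=0$. As $\eta\in L^1$, the product $\bar p\,e^{\bar Y}\eta$ tends to zero along
suitable sequences $m\to0$ and $m\to M$. So, integrating \eqref{calib} and using
\eqref{YE}, we obtain
\[
  \int\Phi(\om)\dd x-\int\Phi(\bar\om)\dd x\,\le\,\frac1{4\pi}\int_0^Mm\eta\dd m
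  \,=\,E(\bar\om)-E(\om)\,.
\]
In case of equality, the second line of \eqref{calib} forces $\eta$ to be constant.
If that constant is not zero, the first line shows that $\Psi$ is affine between
$t$ and $t+\eta$ for every $t>-\log\bar\om(0)$. Then $T$ is constant on the range of
$\bar\om$.
\end{proof}

\begin{cor}\label{cor:conj}
The Gaussian vortex and the algebraic vortices with $\kappa\ge2$ are global
maximizers of their free energy, where $\Phi$ is defined on $(0,\infty)$ by analytic
continuation. Except for $\kappa=2$, the maximizer is unique up to translations.
\end{cor}

\begin{proof}
If $\bar\om=G$, then $\bar\psi=\int_0^1t^{-1}(1-G^t)\dd t$ up to a constant, as is seen
by comparing the radial derivatives. We can therefore take
\begin{equation}\label{PhiG}
  \Phi(w)=\int_1^2\frac{w-w^q}{q(q-1)}\dd q\,,\qquad\hbox{so that}\quad
  T(w)=\int_1^2\frac{w^{q-1}}q\dd q\,,
\end{equation}
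and $T$ is increasing. If $\bar\om=(1+r^2)^{-\kappa}$, the relation
$p'(\bar\om)=-\bar\om\bar\psi'/\bar\om'$ gives
\[
  p'(w)=\frac1{4\kappa(\kappa-1)}\Bigl(1+(\kappa-2)\int_0^1
  \bigl(1-t+t\,w^{-1/\kappa}\bigr)^{1-\kappa}\dd t\Bigr)\,.
\]
Thus $p$ is linear if $\kappa=2$ and strictly convex if $\kappa>2$. As $p(0)=0$, the
ratio $T=p/w$ is constant in the first case and increasing in the second.
\end{proof}

Inequality \eqref{newHLS} follows, because $E(G)=2\pi(\gamma_E-3\log2)$ and
$\int\Phi(G)\dd x=2\pi$. For $1<\kappa<2$, the algebraic vortex is not even a local
maximizer \cite[Section~2.2]{GS}. In general, however, the second variation does
not decide the question, as the next result shows. Its proof is in
Section~\ref{ssecA2}.

\begin{prop}\label{prop:counter}
There is a vortex $\bar\om$ with Gaussian decay, satisfying Hypotheses~\ref{hyp},
such that $-F''(\bar\om)$ is coercive on perturbations of zero mean modulo
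translations, in the sense of \cite[Theorems~2.5 and 2.8]{GS}, whereas
$F(\om)>F(\bar\om)$ for some $\om\in X_M$ with $\om\le\max\bar\om$.
\end{prop}

\section{Uniqueness of statistical equilibria}\label{sec3}

We fix levels $0=\sigma_0<\sigma_1<\dots<\sigma_N$ and areas $a_1,\dots,a_N>0$. We
write $\sigma=(\sigma_1,\dots,\sigma_N)$, $a=(a_1,\dots,a_N)$, and $M=\sigma\cdot a$. A
{\em macrostate} is a measurable map $\rho:\R^2\to[0,1]^N$ such that
\begin{equation}\label{macro}
  \rho_0:=1-\sum_{i=1}^N\rho_i\ge0\,,\qquad\int|x|^2(1-\rho_0)\dd x<\infty\,,
  \qquad\int\rho\dd x=a\,.
\end{equation}
Here $\rho_i(x)$ is the probability of finding the level $\sigma_i$ at the point $x$.
The mean vorticity is $\om=\sigma\cdot\rho\in X_M$, and we write $E(\rho)$, $I(\rho)$ for
$E(\om)$, $I(\om)$. The {\em mixing entropy} is
\[
  S(\rho)=-\int\sum_{i=0}^N\rho_i\log\rho_i\dd x\,.
\]
Let $\om_0=\sum\sigma_i\mathbf1_{\Omega_i}$ be a centered patch, where the sets $\Omega_i$
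are disjoint and $|\Omega_i|=a_i$. We assume that $I_0=I(\om_0)<\infty$, we denote
$E_0=E(\om_0)$, and we define
\[
  \cA=\bigl\{\hbox{centered macrostates with }I(\rho)\le I_0\bigr\}\,,\qquad
  \cA(E_0)=\bigl\{\rho\in\cA\,;\,E(\rho)=E_0\bigr\}\,.
\]
The set $\cA(E_0)$ contains all weak limits of the indicator functions of the sets
$\Omega_i$, when these are transported by the Euler flow issued from $\om_0$. The
constraint on $I$ is an inequality because the second moment may decrease in a weak
limit.

The set $\cA$ is convex and weakly compact in $L^1$, and $E$ is weakly continuous on
it, because its elements are uniformly bounded and have bounded second moments. The
entropy is strictly concave. It is also weakly upper semicontinuous on $\cA$, since
the bounds $-\rho_i\log\rho_i\le|x|\rho_i+e^{-|x|}$ and $-\rho_0\log\rho_0\le1-\rho_0$
control the tails. So $S$ has a unique maximizer $\rho^\infty$ on $\cA$, which is the
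state of infinite temperature.

\begin{thm}\label{thm:MRS}
For any patch $\om_0$ as above, the entropy $S$ has exactly one maximizer $\bar\rho$
on $\cA(E_0)$, and $\bar\rho$ is radially symmetric. If $E_0>E(\rho^\infty)$, there
exist $\beta>0$ and $\gamma\ge0$, with $\gamma(I(\bar\rho)-I_0)=0$, such that $\bar\rho$
is also the only maximizer of the free energy
\begin{equation}\label{cFdef}
  \cF(\rho)=S(\rho)+\beta E(\rho)-\gamma I(\rho)
\end{equation}
among all centered macrostates. In that case the mean vorticity $\bar\om$ is positive
and radially decreasing.
\end{thm}

In the usual terminology, the temperature is $-1/\beta$. To write the equation
satisfied by $\bar\rho$, we denote
\[
  \Pi(h)=\log\Bigl(1+\sum_{i=1}^Ne^{h_i}\Bigr)\quad(h\in\R^N)\,,\qquad
  \vf[\om]=-\beta\psi-\gamma|x|^2\,.
\]
We recall the Gibbs inequality $\Pi(h)\ge h\cdot\rho-\sum_{i=0}^N\rho_i\log\rho_i$, in
which equality holds only if $\rho=\nabla\Pi(h)$. Theorem~\ref{thm:MRS} will be
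deduced from the following statement.

\begin{thm}\label{thm:canon}
Let $\beta>0$ and $\gamma\ge0$. Assume that $\bar\rho$ is a radial macrostate which
solves the mean field equation
\begin{equation}\label{MF}
  \bar\rho=\nabla\Pi\bigl(\bar b+\sigma\,\vf[\bar\om]\bigr)\,,\qquad
  \bar\om=\sigma\cdot\bar\rho\,,
\end{equation}
for some $\bar b\in\R^N$. Then $\cF(\rho)<\cF(\bar\rho)$ for every centered macrostate
$\rho\neq\bar\rho$. In particular, given $\beta,\gamma,\sigma,a$, there is at most one
radial macrostate that solves \eqref{MF}.
\end{thm}

\subsection{The covariance matrix of the levels}\label{ssec31}

Fix $b\in\R^N$. For $\vf\in\R$, we set $\rho(\vf)=\nabla\Pi(b+\sigma\vf)$,
$\varpi(\vf)=\sigma\cdot\rho(\vf)$, and
\[
  \sD(\vf)=\nabla^2\Pi(b+\sigma\vf)=\diag(\rho)-\rho\otimes\rho\,,\qquad
  \sC(\vf)=\int_{-\infty}^\vf\sD\,,\qquad\sP(\vf)=\int_{-\infty}^\vf\sC\,.
\]
As $\varpi'=\sigma\cdot\sD\sigma>0$, we have $\sigma\cdot\sC\sigma=\varpi$. Moreover
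$\rho_0\diag(\rho)\le\sD\le\diag(\rho)$. It follows that, on any half-line
$(-\infty,\vf_1]$,
\begin{equation}\label{compar}
  \sD\,,\ \sC\,,\ \sP\ \hbox{ are comparable to }\diag(e^{\sigma_i\vf})
  \hbox{ as quadratic forms}\,.
\end{equation}

\begin{lem}\label{lem:key}
For all $\vf\in\R$, we have $\sD<\sC\sP^{-1}\sC$.
\end{lem}

\begin{proof}
We say that a positive definite matrix function $\mathsf B$ is {\em strictly
log-concave} if $\mathsf B''<\mathsf B'\mathsf B^{-1}\mathsf B'$. We have to prove that
$\sP$ has this property, and we first show that $\sD$ does. Let $\mathsf H=\sD^{-1}$.
For $U\in\R^N$ and $U_0=-\sum_{i\ge1}U_i$, one has
$U\cdot\mathsf HU=\sum_{i=0}^NU_i^2/\rho_i$. Since $\rho_i'=(\sigma_i-\varpi)\rho_i$ for
$0\le i\le N$, we find
\[
  U\cdot\mathsf H''U=\sum_{i=0}^N\rho_i\ell_i^2+\varpi'\,U\cdot\mathsf HU\,,\qquad
  (\mathsf H'U)_i=\ell_i-\ell_0\,,\qquad\hbox{where}\quad
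  \ell_i=(\varpi-\sigma_i)\frac{U_i}{\rho_i}\,.
\]
Hence $\mathsf H'U\cdot\sD\,\mathsf H'U$ is the variance of $(\ell_0,\dots,\ell_N)$ for the
probability $(\rho_0,\dots,\rho_N)$, which is at most $\sum\rho_i\ell_i^2$. Therefore
\[
  \sD'\sD^{-1}\sD'-\sD''=\sD\bigl(\mathsf H''-\mathsf H'\sD\mathsf H'\bigr)\sD
  \ge\varpi'\,\sD>0\,.
\]
Next, the formula $h\cdot\sD h=\sum_{0\le i<j\le N}\rho_i\rho_j(h_i-h_j)^2$, where $h_0=0$,
shows that $\pm\sD'\le2\sigma_N\sD$. In view of \eqref{compar}, we can apply
Lemma~\ref{lem:prim} in the Appendix first to $\sD$ and then to $\sC$. We conclude
that $\sC$ and $\sP$ are strictly log-concave.
\end{proof}

\subsection{Concavity of the partition function}\label{ssec32}

Let $\bar\rho$ be as in Theorem~\ref{thm:canon}, and let $\bar\vf=\vf[\bar\om]$. This
function is continuous and radially decreasing, hence so is $\bar\om$. Note that
$\bar\rho_i$ is comparable to $e^{\sigma_i\bar\vf}$. For any function $\vf$ such that
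$\vf-\bar\vf$ is bounded, we define
\begin{equation}\label{Wdef}
  W(\vf)=\max_\rho\Bigl(S(\rho)+\int\vf\,\sigma\cdot\rho\dd x\Bigr)
  =\min_{b\in\R^N}\Bigl(\int\Pi(b+\sigma\vf)\dd x-a\cdot b\Bigr)\,,
\end{equation}
where the maximum is over all macrostates. To justify \eqref{Wdef}, observe that the
function of $b$ is finite, smooth and strictly convex. It is also coercive, as is
seen by applying the Gibbs inequality to patches whose areas fill a neighborhood of
$a$. At its minimum point, $\nabla\Pi(b+\sigma\vf)$ is a macrostate, with components
comparable to those of $\bar\rho$. By the Gibbs inequality it is the unique maximizer
in \eqref{Wdef}. We call it the {\em Gibbs state} of $\vf$.

If $\om$ is the mean vorticity of a radial macrostate, \eqref{YE} shows that
$\vf[\om]-\bar\vf$ is bounded. We can thus define
\[
  \cG(\om)=W(\vf[\om])-\beta E(\om)\,.
\]

\begin{prop}\label{prop:prekopa}
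Let $\om\neq\bar\om$ be the mean vorticity of a radial macrostate. If $\om$ is
continuous, positive and nonincreasing, then $\cG(\om)<\cG(\bar\om)$.
\end{prop}

\begin{proof}
{\bf Step 1: The interpolation.} Let $\bar Y,Y\in C^1(0,M)$ correspond to
$\bar\om,\om$, and let $\eta=Y-\bar Y\not\equiv0$. For $t\in[0,1]$, let $\vf(t,y)$ be the
potential $-\beta\psi-\gamma|x|^2$, where $\psi$ is given by \eqref{YE} with
$Y_t=\bar Y+t\eta$ in place of $Y$. We denote $k_0=\beta/(4\pi)$, $m=Y_t^{-1}(y)$ and
$\mu=1/Y_t'(m)$. Differentiating \eqref{YE}, we find
\begin{equation}\label{derivs}
\begin{split}
  \partial_t\vf&=-k_0\int_m^M\eta\dd m'\,,\qquad\partial_t^2\vf=-k_0\,\eta(m)^2\mu\,,\qquad
  \partial_t\partial_y\vf=k_0\,\eta(m)\mu\,,\\
  k&:=-\partial_y^2\vf=k_0\mu+\gamma e^y/\pi>0\,.
\end{split}
\end{equation}
In particular $(\partial_t\partial_y\vf)^2\le-k\,\partial_t^2\vf$, and $\partial_t\vf$ is
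bounded. Since both vorticities are nonincreasing, we have $Y',\bar Y'\ge1/M$, hence
$\mu\le M$. The function $\eta$ is bounded near $m=0$. Near $m=M$, both $Y$ and $\bar Y$
are bounded from below, so that $|\eta(m)|\le C(1+|y|)$ locally uniformly in
$t\in(0,1)$.

These bounds, and the finiteness of $I(\bar\rho)$, imply that
$\cW(t,b)=\int\Pi(b+\sigma\vf(t,y))e^y\dd y-a\cdot b$ is of class $C^2$ on
$(0,1)\times\R^N$. Its minimum point $b(t)$ is of class $C^1$, by the implicit function
theorem. The function $W(t)=\cW(t,b(t))$ is of class $C^2$ on $(0,1)$, and is continuous
on $[0,1]$ because $|W(\vf_1)-W(\vf_2)|\le M\|\vf_1-\vf_2\|_{L^\infty}$.

\smallskip\noindent{\bf Step 2: $W''<0$ on $(0,1)$.} Fix $t$. We use the notation of
Section~\ref{ssec31} with $b=b(t)$, all functions being evaluated at $\vf(t,y)$. Let
\[
  \xi=b'(t)+\sigma\,\partial_t\vf\,,\qquad U(y)=\int_{-\infty}^y\sD\xi\,e^{y'}\dd y'\,.
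\]
Differentiating the relation $\nabla_b\cW(t,b(t))=0$, we see that $U(+\infty)=0$ and
\begin{equation}\label{W2}
  W''(t)=\int_\R\varpi\,\partial_t^2\vf\,e^y\dd y+Z\,,\qquad\hbox{where}\quad
  Z=\int_\R\xi\cdot\sD\xi\,e^y\dd y\,.
\end{equation}
Since $\xi$ is bounded, the quantity $Z$ has the two expressions
\begin{equation}\label{Ztwo}
  Z=\int_\R e^{-y}\,U'\cdot\sD^{-1}U'\dd y=-\int_\R(\partial_t\partial_y\vf)\,\sigma\cdot U\dd y\,.
\end{equation}
To estimate the first one from below, we introduce the symmetric matrices
\[
  \sK=\sC^{-1}\sP\sC^{-1}\,,\qquad\sR(y)=e^{-y}\bigl(\sK+(\partial_y\vf)\,\sC^{-1}\bigr)\,.
\]
The derivatives of $\sC^{-1}$ and $\sK$ with respect to $\vf$ are $-\sC^{-1}\sD\sC^{-1}$ and
$\sC^{-1}-\sC^{-1}\sD\sK-\sK\sD\sC^{-1}$. So all terms containing $\partial_y\vf$ cancel in
the Riccati expression
\[
  \partial_y\sR+e^y\,\sR\sD\sR=-e^{-y}\bigl(k\,\sC^{-1}+\sK-\sK\sD\sK\bigr)\,.
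\]
Completing the square, we deduce that
\begin{equation}\label{Ricc}
\begin{split}
  e^{-y}\,U'\cdot\sD^{-1}U'&\ge2\,U'\cdot\sR U-e^y\,U\cdot\sR\sD\sR U\\
  &=(U\cdot\sR U)'+e^{-y}\,U\cdot\bigl(k\,\sC^{-1}+\sK-\sK\sD\sK\bigr)U\,.
\end{split}
\end{equation}

We claim that $U\cdot\sR U\to0$ as $y\to\pm\infty$. As $y\to-\infty$, this holds because
$U=O(e^y)$ and $\sR=O(e^{-y})$. For large $y$, note that $y+\sigma_i\vf$ is concave and
that its exponential is integrable. Hence its derivative is at most
$-c(1+|\partial_y\vf|)$, for some $c>0$. As $|(\sD\xi)_i|\le C\rho_i$, we get
$|U_i|\le C\rho_ie^y/(1+|\partial_y\vf|)$. Then \eqref{compar} gives
$|U\cdot\sR U|\le C\sum_{i\ge1}\rho_ie^y\to0$, as claimed.

By Lemma~\ref{lem:key}, the matrix $\sK-\sK\sD\sK=\sK(\sK^{-1}-\sD)\sK$ is positive
definite. By the Cauchy--Schwarz inequality,
$(\sigma\cdot U)^2\le\varpi\,U\cdot\sC^{-1}U$. Integrating \eqref{Ricc}, we thus obtain
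\[
  Z\ge\int_\R\frac{k\,(\sigma\cdot U)^2}{\varpi\,e^y}\dd y\,,
\]
with strict inequality unless $U\equiv0$. We now write $Z=2Z-Z$ and use
\eqref{Ztwo}. If $U\not\equiv0$, this gives
\[
  Z<\int_\R\Bigl(-2(\partial_t\partial_y\vf)\,\sigma\cdot U-\frac{k(\sigma\cdot U)^2}{\varpi e^y}
  \Bigr)\dd y\le\int_\R\frac{(\partial_t\partial_y\vf)^2}k\,\varpi\,e^y\dd y
  \le-\int_\R\varpi\,\partial_t^2\vf\,e^y\dd y\,,
\]
so that $W''(t)<0$. If $U\equiv0$, then $Z=0$ and the same conclusion follows from
\eqref{derivs} and \eqref{W2}, because $\eta\not\equiv0$.

\smallskip\noindent{\bf Step 3: The slope at $t=0$.} As $\vf$ is concave in $t$, we have
$\vf(t,\cdot)\le\bar\vf+t\,\partial_t\vf(0,\cdot)$, where the last function is bounded.
Since $\Pi$ is increasing in each variable, \eqref{MF} implies
\[
  W(t)\le\cW(t,\bar b)\le W(0)+t\int\bar\om\,\partial_t\vf(0,\cdot)\dd x+O(t^2)\,.
\]
By \eqref{derivs} and \eqref{YE}, the last integral is equal to
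$-k_0\int_0^Mm\eta\dd m=\beta(E(\om)-E(\bar\om))$. As $W$ is strictly concave, we conclude
that $W(1)<W(0)+\beta(E(\om)-E(\bar\om))$, which is the desired result.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:MRS} and \ref{thm:canon}}\label{ssec33}

We first define the rearrangement of a macrostate $\rho$ with mean vorticity $\om$. Let
$\Gamma(\om)$ be the conditional expectation of $\rho$ given $\om$, for the Lebesgue
measure on $\{\om>0\}$, and set $\Gamma(0)=0$. Then $\rho^\sharp=\Gamma(\om^*)$ is a radial
macrostate with mean vorticity $\om^*$. By Jensen's inequality and (iii),
\begin{equation}\label{sharp}
  S(\rho^\sharp)\ge S(\rho)\,,\qquad E(\rho^\sharp)\ge E(\rho)\,,\qquad I(\rho^\sharp)\le I(\rho)\,.
\end{equation}
If $\rho$ is centered and the first two inequalities are equalities, then
$\rho=\rho^\sharp$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:canon}]
For a radial macrostate $\rho$ with mean vorticity $\om$, we have
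\begin{equation}\label{FG}
  \cF(\rho)=S(\rho)+\int\vf[\om]\,\om\dd x-\beta E(\om)\le\cG(\om)\,,
\end{equation}
with equality only if $\rho$ is the Gibbs state $\rho'$ of $\vf[\om]$. In particular
$\cF(\bar\rho)=\cG(\bar\om)$. On the other hand, if $\om'=\sigma\cdot\rho'$, expanding the
quadratic form $E$ gives
\[
  \cF(\rho')=\cG(\om)+\beta E(\om'-\om)\ge\cG(\om)\,.
\]
Now let $\rho$ be any centered macrostate, and let $\rho'$ be the Gibbs state of
$\vf[\om^*]$. Its mean vorticity $\om'$ is continuous, positive and radially decreasing.
By Proposition~\ref{prop:prekopa},
\[
  \cF(\rho)\le\cF(\rho^\sharp)\le\cG(\om^*)\le\cF(\rho')\le\cG(\om')\le\cG(\bar\om)=\cF(\bar\rho)\,.
\]
If equality holds throughout, then $\rho=\rho^\sharp=\rho'$ and $\om'=\bar\om$. So $\rho$
is the Gibbs state of $\vf[\bar\om]$, which is $\bar\rho$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:MRS}]
Assume first that $E_0\le E(\rho^\infty)$. The set $\cA\cap\{E\le E_0\}$ is convex and
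weakly compact, so that $S$ has a unique maximizer on it, which is radial by
uniqueness. Its energy is $E_0$, since otherwise we could increase $S$ by moving
slightly toward $\rho^\infty$. This proves the theorem in that case.

Assume now that $E_0>E(\rho^\infty)$. The entropy attains its maximum on
$\cA\cap\{E\ge E_0\}$, and by the same argument all maximizers lie in $\cA(E_0)$. In view
of \eqref{sharp}, there is a radial maximizer $\bar\rho$ whose mean vorticity $\bar\om$ is
nonincreasing. We look for Lagrange multipliers.

Let $\rho$ be a macrostate with $I(\rho)\le I_0$ and $\int\bar\psi(\om-\bar\om)\dd x\le0$.
Then $E(\rho)\ge E_0$ by (ii), and centering $\rho$ can only decrease $I$. Thus
$S(\rho)\le S(\bar\rho)$. This means that $\bar\rho$ maximizes a concave functional under
finitely many linear constraints. By the supporting hyperplane theorem in $\R^{N+3}$,
there exist $\lambda,\beta,\gamma\ge0$ and $\bar b\in\R^N$, not all zero, such that
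$\gamma(I(\bar\rho)-I_0)=0$ and such that $\bar\rho$ maximizes
\begin{equation}\label{FJ}
  \lambda S(\rho)+\int\bigl(\bar b+\sigma\,\vf[\bar\om]\bigr)\cdot\rho\dd x
\end{equation}
among all $\rho$ satisfying the first two conditions in \eqref{macro}.

Suppose that $\lambda=0$. We cannot have $\beta=\gamma=0$, because the areas $\int\rho\dd x$
can be varied freely near $a$. So $\vf[\bar\om]$ is strictly decreasing in $|x|$. Applying
the bathtub principle to each function $\rho_i+\dots+\rho_N$, we find $\bar\om=\om_0^*$.
Then $E(\om_0)=E(\om_0^*)$, hence $\om_0=\om_0^*$. By the bathtub principle again, $\om_0$
is then the only minimizer of $I$, and $\cA$ is reduced to a point. This contradicts
$E_0>E(\rho^\infty)$.

We can thus take $\lambda=1$, and maximizing \eqref{FJ} pointwise we obtain \eqref{MF}.
Moreover $\beta>0$, for otherwise $\bar\rho$ would maximize $S$ on $\cA$. So
Theorem~\ref{thm:canon} applies. Any maximizer $\rho$ of $S$ on $\cA(E_0)$ satisfies
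$\cF(\rho)\ge\cF(\bar\rho)$, because $\gamma I(\rho)\le\gamma I_0=\gamma I(\bar\rho)$. We conclude
that $\rho=\bar\rho$.
\end{proof}

\section{The effect of viscosity}\label{sec4}

In self-similar variables \cite{GW}, the vorticity equation reads
\begin{equation}\label{NS}
  \partial_t\om+\alpha\,\nabla^\perp\psi\cdot\nabla\om=\cL\om\,,\qquad
  \cL=\Delta+\tfrac12\,x\cdot\nabla+1\,.
\end{equation}
We normalize the mass to $M=4\pi$, so that the circulation Reynolds number is
$4\pi|\alpha|$ and $G=e^{-|x|^2/4}$ is a steady state. In this section $F$ is the free
energy of $G$, with $\Phi$ as in \eqref{PhiG}, and $\cD(\om)=F(G)-F(\om)$. We know from
Corollary~\ref{cor:conj} that $\cD\ge0$ on $X_{4\pi}$.

For $\om\in X_{4\pi}\cap L^2$ and $1\le q\le2$, we define
\[
  n(q)=\frac q{4\pi}\int\om^q\dd x\,,\qquad j(q)=\frac1\pi\int|\nabla\om^{q/2}|^2\dd x
  \in[0,\infty]\,.
\]
Note that $n(1)=1$, and that $n\equiv j\equiv1$ if $\om=G$. The production rate of the
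free energy will turn out to be
\begin{equation}\label{Qdef}
  \cQ(\om)=4\pi\int_1^2\frac{j(q)-n(q)}{q^2}\dd q-2\pi\bigl(n(2)-1\bigr)\,.
\end{equation}
We use the logarithmic Sobolev inequality \cite{Gr} in the stable form proved by
Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}. With respect to Lebesgue's
measure, it asserts the existence of $c_0>0$ such that
\begin{equation}\label{LSI}
  \|\nabla v\|_{L^2}^2-\lambda\int v^2\Bigl(\log\frac{v^2}{\|v\|_{L^2}^2}+2+\log\frac\pi\lambda
  \Bigr)\dd x\ge c_0\lambda\inf_{c\in\R,\,z\in\R^2}\bigl\|v-c\,e^{-\lambda|x-z|^2/2}\bigr\|_{L^2}^2\,,
\end{equation}
for all $\lambda>0$ and all nonzero $v\in H^1(\R^2)$ with $v^2\log v^2\in L^1$. If
$v=\om^{q/2}$ with $1<q<2$, and $\lambda=q/4$, the left-hand side is $\pi\delta(q)$, where
\begin{equation}\label{deltadef}
  \delta(q)=j(q)-n(q)-qn'(q)+n(q)\log n(q)\ge0\,.
\end{equation}

\begin{thm}\label{thm:H}
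There is an absolute constant $c>0$ such that the following holds.\\[1mm]
1) If $\om\in X_{4\pi}\cap L^2$, then
\begin{equation}\label{Qequiv}
  \frac{4\pi}5\int_1^2\frac{\delta(q)}{q^2}\dd q\le\cQ(\om)\le4\pi\int_1^2\frac{\delta(q)}{q^2}\dd q\,,
  \qquad\hbox{and}\qquad\cQ(\om)\ge c\,d(\om)^2\,.
\end{equation}
2) If $\alpha\in\R$ and $\om_0\in X_{4\pi}$ with $F(\om_0)>-\infty$, the solution of \eqref{NS}
with initial data $\om_0$ satisfies $\frac{\rm d}{{\rm d}t}F(\om(t))=\cQ(\om(t))$ for almost
every $t>0$, and
\begin{equation}\label{Hthm}
  \cD(\om(t))+\int_0^t\cQ(\om(t'))\dd t'\le\cD(\om_0)\,,\qquad t>0\,.
\end{equation}
3) If $\om\in X_{4\pi}$, then $\cD(\om)\ge c\,d(\om)^2$.
\end{thm}

Estimate \eqref{intro:stab} follows by combining the three assertions.

\begin{rem}
If $f$ is smooth, compactly supported and has zero mean, the terms of order $\ve^2$ in
$\cD(G+\ve f)$ and $\cQ(G+\ve f)$ are the quadratic forms $J(f)$ and $Q(f)$ of
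\cite[Section~4]{GS}. So the sign of both forms is a consequence of
Theorem~\ref{thm:H}. This expansion also shows that the power $2$ of the distance
cannot be lowered.
\end{rem}

\subsection{The production of free energy}\label{ssec41}

\begin{proof}[\bf Proof of 1)]
We may assume that $\int_1^2j\dd q<\infty$. As in Gross's proof of hypercontractivity, we
treat the exponent $q$ as a time variable. Let $\zeta=\log n$ and $g(z)=ze^z-e^z+1\ge0$.
The function $\zeta$ is continuous on $[1,2]$, smooth on $(1,2)$, and $\zeta(1)=0$.
Inserting \eqref{deltadef} into \eqref{Qdef}, and integrating by parts the term $n'/q$,
we find
\begin{equation}\label{Qid}
  \cQ(\om)=4\pi\int_1^2\frac{\delta(q)-g(\zeta(q))}{q^2}\dd q\,.
\end{equation}
This gives the upper bound in \eqref{Qequiv}. Next, the left-hand side of \eqref{LSI} is
nonnegative for every $\lambda$, and optimizing over $\lambda$ we get $j\ge e^{q\zeta'}$. Set
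\[
  \theta(q)=1-\frac54\log\frac2q\,,\qquad z=\frac\zeta\theta\,,\qquad
  \Sigma(q)=\frac\theta q\,(e^z-1)\,.
\]
Since $\log2<4/5$, we have $0<\theta\le1$ on $[1,2]$. Moreover $\Sigma(1)=0$,
$\Sigma(2)=(n(2)-1)/2$, and
\[
  q^2\Sigma'=e^zq\zeta'-\theta(e^z-1)-\tfrac54\,g(z)\,.
\]
By convexity of the exponential, $e^{q\zeta'}\ge e^zq\zeta'+1-g(z)$ and
$n=e^{\theta z}\le1+\theta(e^z-1)$. Therefore
\[
  j-n-q^2\Sigma'\ge\tfrac14\,g(z)\ge\tfrac14\,g(\zeta)\,,
\]
where the last step uses that $g$ decreases on $\R_-$ and increases on $\R_+$. Dividing by
$q^2$ and integrating, we arrive at
\begin{equation}\label{Qg}
  \cQ(\om)\ge\pi\int_1^2\frac{g(\zeta(q))}{q^2}\dd q\,.
\end{equation}
The lower bound in \eqref{Qequiv} follows from \eqref{Qid} and \eqref{Qg}.

In particular, there exists $q\in(1,3/2)$ such that $\delta(q)+g(\zeta(q))\le C\cQ(\om)$. By
\eqref{LSI}, after a translation, the function $\om^{q/2}$ is within $C\cQ(\om)^{1/2}$ in
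$L^2$ of a nonnegative multiple of $G^{q/2}$. The ratio of the norms of $\om^{q/2}$ and
$G^{q/2}$ is $\sqrt n$, and $(\sqrt n-1)^2\le g(\zeta)$. Hence
$\|\om^{q/2}-G^{q/2}\|_{L^2}^2\le C\cQ(\om)$. Finally, as $\om$ and $G$ have the same mass,
\[
  \|\om-G\|_{L^1}=2\int(G-\om)_+\dd x\le\frac4q\int G^{1-q/2}\,|G^{q/2}-\om^{q/2}|\dd x
  \le C\cQ(\om)^{1/2}\,.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of 2)]
Equation \eqref{NS} is globally well-posed in $L^1$, and its solutions are smooth and
bounded for $t>0$ \cite{BA}. They are obtained from $\om_0$ through a positive kernel with
a Gaussian upper bound \cite{CL2}. So $\om(t)\in X_{4\pi}\cap L^\infty$ for $t>0$, and
$t\mapsto\om(t)\log(2+|x|)$ is continuous in $L^1$ up to $t=0$. The classical balance laws
for the energy and for the $L^q$ norms take the following form in self-similar variables:
\[
  \frac{\rm d}{{\rm d}t}E(\om)=2\pi-\int\om^2\dd x\,,\qquad
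  \frac{\rm d}{{\rm d}t}\int\frac{\om-\om^q}{q(q-1)}\dd x=\frac{4\pi}{q^2}\bigl(j(q)-n(q)\bigr)\,.
\]
They do not involve $\alpha$. We integrate them over $t'\in[t_0,t]$, where $t_0>0$, and the
second one over $q\in(1,2)$. Fubini's theorem applies because $j\ge0$ and because the sign
of $\om-\om^q$ does not depend on $q$. We obtain
$F(\om(t))-F(\om(t_0))=\int_{t_0}^t\cQ(\om(t'))\dd t'$.

It remains to check that $\liminf_{t_0\to0}F(\om(t_0))\ge F(\om_0)$. For the entropy, this
follows from the bound $\int\om(t_0)^q\le e^{(q-1)t_0}\int\om_0^q$, since
$\int_1^2\!\int\om_0^q\dd x\dd q<\infty$ when $F(\om_0)>-\infty$. For the energy, we use Fatou's
lemma in the region $|x-x'|<1$, and the continuity of the logarithmic moment elsewhere.
\end{proof}

\subsection{Coercivity of the free energy}\label{ssec42}

\begin{proof}[\bf Proof of 3)]
As $d\le8\pi$, we may assume that $\cD=\cD(\om)$ is small. We apply \eqref{Hthm} with
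$\alpha=0$. Undoing the self-similar variables, we see that
\[
  d(e^{t\cL}\om)=\inf_z\bigl\|e^{\tau\Delta}\bigl(\om-G(\cdot-z)\bigr)\bigr\|_{L^1}\,,\qquad
  \tau=e^t-1\,,
\]
and this is a nonincreasing function of $t$. Given $\ve\in(0,1/2)$, we can therefore
translate $\om$ so that $f=\om-G$ satisfies
\begin{equation}\label{weak}
  \|e^{\ve\Delta}f\|_{L^1}^2\le C\,\cD/\ve\,.
\end{equation}
To improve this weak bound, we expand $F$ at $G$ and obtain
\begin{equation}\label{DB}
  \cD=B-E(f)\,,\qquad B=\int b\dd x\,,\qquad b=\int_G^\om(\om-w)A(w)\dd w\,,
\end{equation}
where $A(w)=-\Phi''(w)=\int_0^1w^{t-1}\dd t$. The function $A$ is decreasing and
$A(w)\ge\frac12w^{-1/2}$, so that
\begin{equation}\label{blow}
  b\ge\tfrac14\,f^2\max(\om,G)^{-1/2}\,.
\end{equation}
In particular $\|f\|_{L^1}=2\int(G-\om)_+\le CB^{1/2}$, and it suffices to prove that
$B\le C\cD$. By (ii) we have $E(f)=\int_0^\infty\|e^{\tau\Delta}f\|_{L^2}^2\dd\tau$, and we split
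this integral into three parts.

\smallskip\noindent{\bf Small times.} Let $f_1,f_2$ be the restrictions of $f$ to
$\{\om\le2\}$ and $\{\om>2\}$. By \eqref{blow}, the quantities $\|f_1\|_{L^2}^2$,
$\|f_2\|_{L^{3/2}}^{3/2}$ and $\|f_2\|_{L^1}$ are bounded by $CB$. As also $\|f_2\|_{L^1}\le4\pi$,
we get $\|f_2\|_{L^{6/5}}^2\le\|f_2\|_{L^1}\|f_2\|_{L^{3/2}}\le CB$. Thus
$\|e^{\tau\Delta}f\|_{L^2}^2\le C(1+\tau^{-2/3})B$, and the interval $(0,2\ve)$ contributes at
most $C\ve^{1/3}B$.

\smallskip\noindent{\bf Intermediate times.} If $\tau\ge2\ve$, \eqref{weak} gives
$\|e^{\tau\Delta}f\|_{L^2}^2\le C\ve^{-2}\cD$. So the interval $(2\ve,1/\ve)$ contributes at most
$C\ve^{-3}\cD$.

\smallskip\noindent{\bf Large times.} Let $R$ be large, and let
$\Omega=\{|x|\ge R\,;\,\om(x)\ge e^{-|x|}\}$. All constants below are independent of $R$. As
$A(w)\ge(2w|\log w|)^{-1}$ for $w\le1/2$, we have on $\Omega$
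\[
  b\ge\frac\om2\int_G^{e^{-|x|}/2}A(w)\dd w\ge c\,\om\log|x|\,,\qquad\hbox{and}\qquad|f|\le\om\,.
\]
Outside $\Omega$, either $|x|<R$ or $\max(\om,G)\le e^{-|x|}$. So \eqref{blow} implies
$\int_{\Omega^c}|x||f|\dd x\le CRB^{1/2}$. Since $f$ has zero mean,
\[
  \|e^{\tau\Delta}f\|_{L^2}\le C\tau^{-1/2}\int|f|\min\bigl(1,|x|\tau^{-1/2}\bigr)\dd x\,.
\]
Applying the Cauchy--Schwarz inequality on $\Omega$, we deduce that the interval
$(1/\ve,\infty)$ contributes at most
\[
  C\ve R^2B+C\Bigl(\int_\Omega\om\dd x\Bigr)\int_\Omega\om\log|x|\dd x
  \le C\Bigl(\ve R^2+\int_{|x|\ge R}\om\dd x\Bigr)B\,.
\]
Moreover $\int_{|x|\ge R}\om\le2\int_{|x|\ge R/2}e^{\ve\Delta}\om\le Ce^{-R}+C(\cD/\ve)^{1/2}$, by
\eqref{weak}.

\smallskip
Collecting these estimates in \eqref{DB}, we arrive at
\[
  B\le C\Bigl(\ve^{1/3}+\ve R^2+e^{-R}+(\cD/\ve)^{1/2}\Bigr)B+C\ve^{-3}\cD\,.
\]
We choose $R$ large, and then $\ve$ small. If $\cD$ is small enough, the first term is at
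most $B/2$. As $B$ is finite, we conclude that $B\le C\cD$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Primitives of log-concave matrix functions}\label{ssecA1}

The following lemma is a one-dimensional instance of the matrix-valued Pr\'ekopa theorem
\cite{Ra,CE}. We include a proof because we need the strict inequality.

\begin{lem}\label{lem:prim}
Let $\mathsf B$ be a $C^2$ function on $\R$ with values in positive definite matrices, which
is integrable at $-\infty$, and let $\mathsf A(\vf)=\int_{-\infty}^\vf\mathsf B$. Assume that
$\pm\mathsf B'\le C\mathsf B$ and $\mathsf A\le C\mathsf B$ near $-\infty$. If $\mathsf B$ is strictly
log-concave, so is $\mathsf A$.
\end{lem}

\begin{proof}
Fix $\vf_0\in\R$ and a vector $e\neq0$. Let $h=\mathsf A(\vf_0)^{-1}\mathsf B(\vf_0)e$ and
$V(\vf)=\mathsf B(\vf)^{-1}\mathsf A(\vf)h$. Then $V(\vf_0)=e$ and
$h=V'+\mathsf B^{-1}\mathsf B'V$, hence
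\[
  h\cdot\mathsf Bh=V'\cdot\mathsf BV'+(V\cdot\mathsf B'V)'
  +V\cdot\bigl(\mathsf B'\mathsf B^{-1}\mathsf B'-\mathsf B''\bigr)V\,.
\]
Near $-\infty$ we have $|V\cdot\mathsf B'V|\le C\,h\cdot\mathsf A\mathsf B^{-1}\mathsf Ah\le
C\,h\cdot\mathsf Ah\to0$. Integrating over $(-\infty,\vf_0)$, we obtain
$h\cdot\mathsf A(\vf_0)h>e\cdot\mathsf B'(\vf_0)e$. This is the inequality
$e\cdot\mathsf A'\mathsf A^{-1}\mathsf A'e>e\cdot\mathsf A''e$ at $\vf_0$.
\end{proof}

\subsection{A local maximizer that is not global}\label{ssecA2}

\begin{proof}[\bf Proof of Proposition~\ref{prop:counter}]
For $\ve>0$ and $L\in[1,\infty]$, consider
\[
  \bar\om=G+\ve\,(1+r^2)^{-3/2}e^{-r^2/L^2}\,.
\]
Hypotheses~\ref{hyp} hold, and $|\bar\om'|\le C(1+r)^{-4}$ uniformly in $L$. Coercivity for
nonradial perturbations is given by \cite[Theorem~2.5]{GS}. For radial perturbations, let
$\chi=(-\bar\om'/\bar\psi')^{1/2}$. According to \cite[Section~2.3]{GS}, we need the coercivity
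of $1-\mathcal K$ on the orthogonal complement of $\chi$ in $L^2(r\dd r)$, where $\mathcal K$ has
kernel $-\chi(r)\chi(r')\log\max(r,r')$. This property holds for $\ve=0$
\cite[Section~2.2]{GS}. Now $\chi^2$ differs from its value at $\ve=0$ by at most
$C\ve(1+r)^{-3}$. So $\chi$ and $\mathcal K$ converge as $\ve\to0$, in $L^2$ and in the
Hilbert--Schmidt norm, uniformly in $L$. We fix $\ve>0$ so small that coercivity holds for
all $L$.

Let $\om_R$ be the uniform distribution of mass $M=\int\bar\om\dd x$ on the disc of radius $R$.
If $L=\infty$, then $\bar\psi\sim\frac M{2\pi}\log r$ and $\bar\om\sim\ve r^{-3}$ at infinity, so that
$\Phi(w)\sim\frac M{6\pi}\,w\log(1/w)$ as $w\to0$. It follows that
\[
  F(\om_R)=\Bigl(\frac{M^2}{3\pi}-\frac{M^2}{4\pi}+o(1)\Bigr)\log R\,,\qquad\hbox{as }R\to\infty\,.
\]
We fix $R$ so large that $F(\om_R)>F(\bar\om)$ and $\om_R<1$. By dominated convergence in the
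formula $\Phi(\bar\om(r))=\int_r^\infty\bar\psi\,|\bar\om'|\dd r'$, both $F(\om_R)$ and $F(\bar\om)$ are
continuous at $L=\infty$. So the inequality persists for large finite $L$.
\end{proof}

\end{document}
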